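\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bilip}{bilip}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\area}{area}

\title{Polynomial Bilipschitz Extension from Separated Nets in All Dimensions but Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\geq3$ and $d\neq4$. We show that each $L$-bilipschitz mapping $\Z^d\to\R^d$ is the restriction of a bilipschitz homeomorphism of $\R^d$ whose constant is bounded by a polynomial in $L$. The same holds for every separated net. Such a bound was previously known in the plane, by work of Dymond and Kalu\v{z}a. The main new tool is an engulfing theorem with polynomial control of the bilipschitz constant. It is proved by a piecewise linear construction with boundedly many rounds when $d\geq5$, and by least area discs when $d=3$.
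\end{abstract}

\section{Introduction.}

Kirszbraun's theorem extends a Lipschitz mapping from any subset of a Euclidean space with no loss in the constant. For bilipschitz mappings there are two separate questions: whether an extension exists, and how much distortion it needs. For a circle in the plane the first was answered by Tukia~\cite{Tuk}. The second took three decades longer. Daneri and Pratelli~\cite{DP} found a polynomial bound, and Kovalev~\cite{Kov} a linear one.

Alestalo, Trotsenko and V\"ais\"al\"a~\cite[4.4]{ATV} asked for extensions with a controlled constant from $\Z^d$ and from general separated nets of $\R^d$; see also the problem of Navas in~\cite[2.6.1]{Adi}. Dymond and Kalu\v{z}a~\cite{DK1} settled the case $d=2$, with the polynomial bound $10^{20000}L^{6000}$ for an $L$-bilipschitz mapping of $\Z^2$. Their proof depends on the planar Schoenflies theorem for bilipschitz curves, whose higher dimensional analogue is false. In~\cite{DK2} they reduce the case $d\geq3$ to two conjectures, which they leave open.

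This paper is about the size of the constant in higher dimensions. Geometric topology has strong theorems for replacing an approximate homeomorphism by a true one~\cite{CF,Jak}, and a homeomorphism by a locally bilipschitz one~\cite{Sul,TV}. They come without rates, and the uniform constants drawn from them rest on compactness. Polynomial bounds cannot be taken for granted here. An unknotted polygon in $\R^3$ may bound only exponentially complicated embedded discs~\cite{HST}, and in high dimensions the cost of unknotting a hypersphere has no computable bound~\cite{Nab}. We show that extension from a separated net nevertheless has polynomial cost, in every dimension except possibly four.

\subsection*{Main Results and Strategy.}

A set $X\subseteq\R^d$ is \emph{$s$-separated} if its points are at mutual distance at least $s$, and an \emph{$R$-net} if every point of $\R^d$ is within distance $R$ of it.

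\begin{thm}\label{thm:main}
Let $d\geq3$, $d\neq4$. There is $C=C(d)$ with the following property. Let $L\geq1$, $0<s\leq R$, let $X\subseteq\R^d$ be an $s$-separated $R$-net and let $f\colon X\to\R^d$ be $L$-bilipschitz. Then there is a bilipschitz homeomorphism $F$ of $\R^d$ with $F|_X=f$ and
\[
\bilip(F)\leq(2LR/s)^{C}.
\]
\end{thm}

We have not computed the exponent. Applying the theorem to the lattice $2LA\Z^d$ gives a statement about quasi-isometries.

\begin{cor}
Let $d\geq3$, $d\neq4$, $L\geq1$ and $A>0$. Suppose that $f\colon\R^d\to\R^d$ satisfies
\[
L^{-1}\norm{x-y}-A\leq\norm{f(x)-f(y)}\leq L\norm{x-y}+A\qquad\text{for all }x,y.
\]
Then $f$ is within distance $(2L)^{C}A$ of a $(2L)^{C}$-bilipschitz homeomorphism, where $C=C(d)$.
\end{cor}

We do not know whether a polynomial bound holds for $d=4$. Theorem~\ref{thm:main}, applied to $f\times\id_\Z$, gives one only after adding a dimension. There is a reason to expect this case to be different. If a compactly supported homeomorphism of $\R^4$ and its inverse are $\alpha$-H\"older, its restriction to $t\Z^4$ is $O(t^{1-1/\alpha})$-bilipschitz. A polynomial bound would therefore make it a uniform limit of bilipschitz homeomorphisms whenever $\alpha$ is close to $1$. For general topological embeddings, approximation of this kind fails in dimension four~\cite{DS}.

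We now describe the proof. An \emph{$(N,\delta)$-pair} is a pair $(f,g)$ of $N$-Lipschitz mappings $\R^d\to\R^d$ with
\[
\norm{g\circ f-\id}_\infty\leq\delta\qquad\text{and}\qquad\norm{f\circ g-\id}_\infty\leq\delta.
\]
We regard $g$ as a system of approximate coordinates on the target of $f$. The central result says that one can push radially in these coordinates by a true homeomorphism, at polynomial cost.

\begin{thm}\label{thm:engulf}
Let $d\geq3$, $d\neq4$ and $0<\eps<a<b$. There is $C$ such that the following holds for every $N\geq2$ and every $(N,N^{-C})$-pair $(f,g)$. Put $r:=\norm{g}$ and $\theta:=g/r$. Then there is an $N^C$-bilipschitz homeomorphism $H$ of $\R^d$ such that
\begin{enumerate}[(i)]
\item $H$ is the identity outside $\set{a-\eps\leq r\leq b+\eps}$, and $\norm{\theta\circ H-\theta}\leq\eps$ on this set;
\item $H(\set{r\geq a})\subseteq\set{r>b}$.
\end{enumerate}
\end{thm}

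For $d\geq5$, and without the bound, this is radial engulfing in the sense of Connell~\cite{Con} and Bing~\cite{Bin}, who built on Stallings~\cite{Sta}. Their proofs treat one simplex after another, so the bilipschitz constant is multiplied at every simplex. In Section~\ref{s:high} we rearrange engulfing into a number of rounds that depends only on $d$. The case $d=3$ needs a different argument, given in Section~\ref{s:three}.

An \emph{$(\eps,M)$-model} for $(f,g)$ on a closed ball of radius $\rho$ is an $M$-bilipschitz mapping $h$ of that ball into $\R^d$ with $\norm{g\circ h-\id}_\infty\leq\eps\rho$.

\begin{thm}\label{thm:models}
Let $d\geq3$, $d\neq4$ and $\eps>0$. There is $C$ such that every $(L,1)$-pair with $L\geq2$ has an $(\eps,L^C)$-model on every ball of radius at least $L^C$.
\end{thm}

This is proved in Section~\ref{s:models}. Somewhere $f$ is almost affine, which provides one model, but possibly on an exponentially large and distant ball. A radial change of variables turns this exponential range of scales into a polynomial Lipschitz constant. Theorem~\ref{thm:engulf} then carries the model to the ball where it is wanted.

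Finally, the models are glued by Sullivan's method~\cite{Sul,TV}. We go through it in Section~\ref{s:glue} in order to exhibit the polynomial dependence.

\begin{thm}\label{thm:glue}
For each $d\geq2$ there are $\eps_0>0$ and $C$ with the following property. Let $L,M\geq2$ and $\rho\geq L/\eps_0$, and suppose that an $(L,1)$-pair $(f,g)$ has an $(\eps_0,M)$-model on every ball of radius $\rho$. Then there is an $M^C$-bilipschitz homeomorphism $G$ of $\R^d$ with $\norm{g\circ G-\id}_\infty\leq\rho$.
\end{thm}

To correct the values on $X$ we use the following special case of~\cite[Theorem~3.1]{DK2}.

\begin{thm}[Dymond--Kalu\v{z}a]\label{thm:swap}
Let $[x_i,y_i]$ be segments in $\R^d$, $d\geq2$, of length at most $\ell$ and at mutual distance at least $\mu>0$. Then some homeomorphism of $\R^d$ with bilipschitz constant at most $\max\set{16,36\ell^2/\mu^2}$ sends each $x_i$ to $y_i$.
\end{thm}

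\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale so that $R=1$ and put $N:=2L/s$. The letter $C$ denotes constants depending only on $d$. By Kirszbraun's theorem, $f$ and $f^{-1}$ extend to $L$-Lipschitz mappings $f,g\colon\R^d\to\R^d$. Then $\norm{g\circ f-\id}_\infty\leq2L^2$, so $\norm{f(x)-f(-tx)}\to\infty$ as $\norm{x}\to\infty$, uniformly in $t\in[0,1]$. For any $y$, the restriction of $f-y$ to a large sphere is thus homotopic in $\R^d\setminus\set0$ to the odd mapping $f(x)-f(-x)$. By Borsuk's theorem $f$ is onto. Hence $(f,g)$ is an $(L,2L^3)$-pair.

After a rescaling, Theorems~\ref{thm:models} and~\ref{thm:glue} give an $N^C$-bilipschitz homeomorphism $G$ with $\norm{g\circ G-\id}_\infty\leq N^C$. The mapping $u:=G^{-1}\circ f|_X$ is $N^C$-bilipschitz. Since $g(G(u(x)))=x$, it moves points by at most $N^C$.

Let $\nu>0$. We choose points $m_x\in B(x,s/4)$, $x\in X$, one after another. The segment $[m_x,u(x)]$ is to keep distance $\nu$ from all the other points $u(x')$, and distance $\nu^3$ from all earlier segments. At most $N^C$ points and segments are near enough to matter, and the earlier segments are at distance at least $\nu$ from $u(x)$. As $d\geq3$, they exclude a set of directions at $u(x)$ of measure at most $N^C\nu$. The directions leading to $B(x,s/4)$ have measure at least $N^{-C}$. So the choice is possible when $\nu$ is a suitable negative power of $N$.

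Theorem~\ref{thm:swap} now gives $N^C$-bilipschitz homeomorphisms with $\Gamma_1(x)=m_x$ and $\Gamma_2(m_x)=u(x)$ for all $x\in X$. Put $F:=G\circ\Gamma_2\circ\Gamma_1$.
\end{proof}

\section{Preliminaries.}

\subsection*{Notation and conventions.}
We write $B(A,t)$ and $\cl B(A,t)$ for the open and closed $t$-neighbourhoods of a point or set $A$, $B^m$ for the open unit ball of $\R^m$, $I:=[0,1]$ and $\bilip(h):=\max\set{\lip(h),\lip(h^{-1})}$.

Each construction has a parameter $N\geq2$ and some \emph{fixed} data, such as $d,a,b,\eps$, which do not depend on $N$. Constants $c,C$ and the symbol $O(\cdot)$ depend only on fixed data. A positive number is \emph{moderate} if it lies between $N^{-C}$ and $N^C$, where $C$ may also depend on the exponents of moderate numbers chosen earlier. A mapping is \emph{moderate} if its bilipschitz constant is. The number of successive choices will always be bounded in terms of the fixed data.

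Two facts, both proved by estimating along segments, are used without comment. A homeomorphism between open sets which is $M$-bilipschitz on each member of a locally finite closed cover is locally $M$-bilipschitz. A homeomorphism of $\R^d$ which is locally $M$-bilipschitz on an open set, and the identity elsewhere, is $M$-bilipschitz. In particular, homeomorphisms with disjoint supports can be applied simultaneously at no extra cost.

\subsection*{Polyhedra of moderate height.}
The \emph{height} of a rational point is the largest absolute value of a numerator or denominator of its coordinates. A polyhedron has height at most $M$ if it is a union of simplices whose vertices do. Note that there are only $(2M)^C$ such simplices. The height of a piecewise linear (PL) mapping is that of its graph.

\begin{lemma}\label{lem:height}
In Euclidean spaces of fixed dimension, the following hold for polyhedra and PL mappings of moderate height.
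\begin{enumerate}[(i)]
\item Unions, intersections, closures of differences, products, images and preimages have moderate height.
\item Moderately many polyhedra are full subcomplexes of a triangulation of a cube, of moderate height and of any prescribed moderate mesh.
\item Given moderately many polyhedra in $P\times I$, the polyhedron $P$ has a triangulation of moderate height with the following property. Over each open simplex, $P\times I$ is cut into \emph{bands} by the graphs of affine functions $0=t_0<\dots<t_n=1$ of moderate height, and each given polyhedron is a union of graphs and bands. We call these graphs and bands \emph{cells}.
\item Disjoint polyhedra are at moderate distance, and injective PL mappings are moderate.
\end{enumerate}
\end{lemma}
\begin{proof}
By Cramer's rule, all the simplices involved are cut out by hyperplanes whose coefficients have moderate height. All such hyperplanes together divide a large cube into convex cells whose vertices have moderate height. Subdivide by coning each cell from the barycentre of a maximal affinely independent set of its vertices. This gives (i) and (ii). For (iii), subdivide $P$ along the projections of the vertical hyperplanes and of the pairwise intersections of the others.

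For (iv), let $F$ be injective and affine on each of two simplices $\Delta_1,\Delta_2$. Triangulate $\Delta_1\times\Delta_2$ with moderate height so that the maximum norms of $u-v$ and $F(u)-F(v)$ are affine on each simplex. At each vertex both vanish or both are moderate. This proves the second assertion, and the same argument proves the first.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $E$ be the product of a $j$-simplex and an interval, where $m:=d-j-1\geq1$. Let $F\colon E\to\R^d$ be an injective PL mapping of moderate height. Suppose that $F$ is affine on each of the bands between pairwise disjoint affine graphs of moderate height, the first and last being the ends of $E$. Then $F$ extends to a moderate mapping $\Psi\colon E\times\nu B^m\to\R^d$ for some moderate $\nu$.
\end{lemma}
\begin{proof}
Let $A,A'$ be the derivatives of $F$ on adjacent bands. They agree on the hyperplane tangent to the graph between the bands; let $T$ be its image. Project the vertical derivatives of $F$ on the two bands to $T^\perp$. Since $F$ is moderate, the projections have moderate length and their angle falls short of $\pi$ by a moderate amount. Let the columns of $V$ be an orthonormal basis of the complement of their bisector in $T^\perp$. With the right orientation, both $d\times d$ matrices $(A,V)$ and $(A',V)$ are moderate and have positive determinant.

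Use this $V$ on a moderate neighbourhood of the graph. Across each band, join the two prescribed values of $V$ by a path along which $(A,V)$ stays moderate. Such a path, with moderate Lipschitz constant, comes from the singular value decomposition of the block normal to the image of $A$. We obtain a matrix field $V$ on $E$, and put $\Psi(u,y):=F(u)+V(u)y$.

Choose a small moderate $\nu_1$ and a much smaller moderate $\nu$. For $\norm{u-u_0}\leq\nu_1$, the mapping $\Psi$ differs from the moderate mapping $F(u)+V(u_0)y$ by one with Lipschitz constant at most $(\nu+\nu_1)\lip(V)$. This gives the bilipschitz estimate for pairs with $\norm{u-u'}\leq\nu_1$. For the other pairs it follows from that of $F$.
\end{proof}

\subsection*{Collared spheres.}
The next construction is that of Mazur and Morse, in the explicit form used by Gehring~\cite{Geh}. Put $A:=\set{x\in\R^d\colon1/4<\norm x<2}$.

\begin{lemma}\label{lem:schoenflies}
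Let $h\colon A\to\R^d$ be a locally $N$-bilipschitz embedding such that $h(\partial B(0,1))$ surrounds $h(\partial B(0,1/2))$. Then there is a locally $N^C$-bilipschitz embedding $\hat h$ of $B(0,2)$ which equals $h$ where $\norm x\geq1$. Moreover, $\norm{\hat h-\id}_\infty\to0$ as $\norm{h-\id}_\infty\to0$, uniformly in $N$.
\end{lemma}
\begin{proof}
Take $p$ with $\norm p=3/4$. Then $B(h(p),c/N)\subseteq h(A)\subseteq B(h(p),CN)$. Let $\psi$ be a moderate radial homeomorphism which shrinks the larger ball into the smaller and fixes a ball of moderate radius about $h(p)$. Then $k:=h^{-1}\circ\psi\circ h$ is the identity on a ball of moderate radius about $p$. It is enough to construct $\hat k$, since we can then put $\hat h:=\psi^{-1}\circ h\circ\hat k$.

Conjugate by a M\"obius transformation which takes the outside of this last ball to the unit ball. The sets $\set{\norm x>1}\cup\set\infty$ and $\set{\norm x<1/2}$ become round balls $B_1,B_2$ of moderate size and separation. Now $k$ is a homeomorphism from $\R^d\setminus(B_1\cup B_2)$ onto $\R^d\setminus(E_1\cup E_2)$, where $E_i$ is the region bounded by $k(\partial B_i)$. It is the identity outside the unit ball.

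Let $T$ be a translation of length $3$ parallel to a slab of moderate width separating $B_1$ from $B_2$. Let $S$ be a moderate shear equal to $T$ on the side of $B_1$ and to the identity on the side of $B_2$. Let $k_\infty$ be $T^jkT^{-j}$ on $T^j(B(0,1))$ for $j\geq0$, and the identity elsewhere. For $j\geq0$, the mapping $\Phi:=k_\infty Sk_\infty^{-1}$ equals $T$ on $T^j(\partial E_1)$ and the identity on $T^j(\partial E_2)$. Extend it over these holes by the same formulae. It becomes a homeomorphism $\R^d\setminus T^{-1}B_1\to\R^d\setminus E_1$. Thus $\Phi T^{-1}$ maps $\R^d\setminus B_1$ onto $\R^d\setminus E_1$ and equals $k$ on $\partial B_1$. It is locally moderate and has bounded displacement, so it remains locally moderate when the conjugation is undone. This gives $\hat k$.

For $h$ close to the identity, all the auxiliary mappings can be chosen independently of $h$ and $N$. Then $\hat h$ is given by a fixed formula and depends continuously on $h$ in the uniform norm. For $h=\id$ the formula gives a fixed bilipschitz homeomorphism supported in $\cl B(0,1)$. Precomposing $\hat h$ with its inverse yields the last assertion.
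\end{proof}

\section{Engulfing in dimensions five and higher.}\label{s:high}

Let $d\geq5$, let $(f,g)$ be an $(N,\delta)$-pair and let $r,\theta$ be as in Theorem~\ref{thm:engulf}. After a translation of the target, $f(0)=0$, so that $\set{r\leq b}\subseteq\cl B(0,Nb+\delta)$. For fixed $0<\eps<a<b$, call a homeomorphism $H$ \emph{$\eps$-inward} if it satisfies Theorem~\ref{thm:engulf}(i) and $r\circ H\leq r+\eps$.

\begin{prop}\label{prop:pull}
Let $P\subseteq\set{a\leq r\leq b}$ be a polyhedron of moderate height and of dimension at most $k\leq d-3$. If $N\delta$ is small enough in terms of $d,a,b,\eps$, there is a moderate $\eps$-inward homeomorphism $H$ with $H(P)\subseteq\set{r\leq a+\eps}$.
\end{prop}

We will pull $P$ along the track of a homotopy. The track collapses onto the vertical walls through its self-intersections, but these walls may again have dimension $k$. To lower the dimension we first remove one thin column through each wall. This is a variant of Zeeman's piping~\cite{Zee}, and it can be done for all the walls at once.

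\begin{proof}
We use induction on $k$, starting with the empty polyhedron. Fix $\eta>0$ much smaller than $\eps$ and put
\[
\gamma(y,t):=\bigl(t\,r(y)+(1-t)a\bigr)\theta(y),\qquad(y,t)\in P\times I.
\]
For a mapping $F$ of $P\times I$, a \emph{double pair} is a pair $u\neq v$ with $F(u)=F(v)$.

\begin{claim}\label{cl:generic}
There is a PL mapping $F\colon P\times I\to\R^d$ of moderate height with $F(y,1)=y$ and $\norm{g\circ F-\gamma}_\infty\leq\eta$. It is affine and injective on the simplices of a triangulation of moderate height, and their images have diameter at most $\eta/N$. Moreover:
\begin{enumerate}[(a)]
\item the double pairs form a set of dimension at most $2k+2-d\leq k-1$;
\item those with $v\in P\times\set1$ form a set of dimension at most $k-2$;
\item no double pair lies on a single vertical segment $\set y\times I$.
\end{enumerate}
\end{claim}
\begin{proof}
The mapping $F_0(y,t):=f(\gamma(y,t))+y-f(g(y))$ has moderate Lipschitz constant, satisfies $F_0(y,1)=y$, and has $\norm{g\circ F_0-\gamma}_\infty\leq(N+1)\delta$. Triangulate $P\times I$ with small moderate mesh. Keep the values of $F_0$ at the vertices in $P\times\set1$. At the other vertices, which we call free, choose nearby values in a fine rational grid. Extend affinely.

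Let $\Pi$ be a product of two simplices, or the set of pairs in such a product which lie on a common vertical segment. For $(u,v)\in\Pi$ with $u\neq v$, the difference $F(u)-F(v)$ is a linear combination of the values at the vertices. If no free vertex has a non-zero coefficient, it equals $u-v\neq0$. Otherwise its vanishing is a condition of codimension $d$ on the free values. Therefore the double pairs in $\Pi$ form a set of dimension at most $\dim\Pi-d$, unless the free values lie in a semialgebraic set with empty interior. By quantifier elimination, that set lies in the zero set of a non-zero polynomial of degree at most $C$.

There are moderately many sets $\Pi$, so the product of all these polynomials has moderate degree. It cannot vanish on a grid with more points in each coordinate than its degree. Hence values of moderate height can be chosen so that all the dimension bounds hold. The cases $\dim\Pi\leq2k+2$, $2k+1$ and $k+2$ give (a), (b) and (c). Finally, if $F$ were not injective on a $j$-simplex, the double pairs there would have dimension at least $j+1>2j-d$.
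\end{proof}

Write $X'\searrow X$ if for every moderate $\mu$ there is a moderate $O(\eta)$-inward homeomorphism taking $X'$ into $B(X,\mu)$. This relation holds for inclusions. It is transitive along chains of bounded length: choose the homeomorphism for the last step first, and divide $\mu$ by twice its Lipschitz constant.

\begin{claim}\label{cl:cylinder}
Let $Z\subseteq P_0\subseteq P$ and $X\supseteq F\bigl((Z\times I)\cup(P_0\times\set0)\bigr)$ be polyhedra of moderate height. Suppose that $F$ maps $(P_0\setminus Z)\times(0,1]$ injectively into $\R^d\setminus X$. Then $X\cup F(P_0\times I)\searrow X$.
\end{claim}
\begin{proof}
Triangulate $P_0$ by Lemma~\ref{lem:height}(iii), so that $Z$ is a subcomplex and $F$ is affine on each band. Let $X_j$ be the union of $X$ and the sets $F(\sigma\times I)$ with $\dim\sigma\leq j$. It suffices to show that $X_j\searrow X_{j-1}$. Let $\mu$ be given.

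Consider a $j$-simplex $\sigma\not\subseteq Z$. Shrink it about its barycentre by small moderate amounts to get $\sigma''\subseteq\sigma'\subseteq\sigma^+$, in such a way that $F((\sigma\setminus\sigma'')\times I)\subseteq B(X_{j-1},\mu)$. For a small moderate $\tau$, continue $F$ affinely up to $t=1+2\tau$. Lemma~\ref{lem:tube} applies to $\sigma^+\times[\tau/2,1+2\tau]$ and gives a mapping $\Psi$. By Lemma~\ref{lem:height}(iv) we may take $\tau$, and then $\nu$, so small that the tubes
\[
\Psi\bigl(\sigma'\times[\tau,1+\tau]\times\nu B^m\bigr)
\]
are pairwise disjoint, and each meets $X_j$ only in $F(\sigma'\times[\tau,1])$.

Let $\phi$ be the increasing homeomorphism of $[\tau,1+\tau]$ with $\phi(1)=2\tau$ which is affine on both sides of $1$. Let $\chi\colon\sigma'\times\nu\cl{B^m}\to[0,1]$ have moderate Lipschitz constant, equal $1$ on $\sigma''\times\set0$ and vanish on the boundary. In the coordinates given by $\Psi$, apply
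\[
(x,t,y)\longmapsto\bigl(x,\ t+\chi(x,y)(\phi(t)-t),\ y\bigr).
\]
Do this in all the tubes simultaneously. The result is a moderate homeomorphism. It fixes $x$ and does not increase $t$, so it is $O(\eta)$-inward, because $g\circ F$ is close to $\gamma$. It fixes $X_{j-1}$, maps $F((\sigma\setminus\sigma'')\times I)$ into itself and maps $F(\sigma''\times I)$ into $F(\sigma''\times[0,2\tau])$. For small $\tau$ it therefore takes $X_j$ into $B(X_{j-1},\mu)$.
\end{proof}

Let $\mc D$ be the closure of the set of double pairs and $\Sigma\subseteq P\times I$ its projection. For two simplices, the solutions of $F(u)=F(v)$ form a convex polytope, and $\mc D$ is the union of those polytopes which are not contained in the diagonal. So $\mc D$ has moderate height and dimension at most $k-1$, and it meets the diagonal in dimension at most $k-2$.

Apply Lemma~\ref{lem:height}(iii) to $\Sigma$ and the simplices of Claim~\ref{cl:generic}, and let $K$ be the resulting triangulation of $P$. Let $P'$ be the image under $F$ of all cells of dimension at most $k-1$. These cells cover $\Sigma$. The \emph{walls} are the bands over open $(k-1)$-simplices of $K$.

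\emph{Choice of the columns.} In each open $(k-1)$-simplex $\sigma$ of $K$ we choose a point $x_\sigma$, so that no pair of $\mc D$ has one point above some $x_\sigma$ and the other above some $x_{\sigma'}$ or in $P\times\set1$. Here $\sigma'=\sigma$ is allowed. If $k\leq1$, then $\mc D$ is empty by (a). If $k\geq2$, choose the points in turn. By (b), (c) and the bound on the diagonal part of $\mc D$, the conditions involving $x_\sigma$ alone exclude moderately many polytopes of dimension at most $k-2$. Each earlier segment $\set{x_{\sigma'}}\times I$ meets $\Sigma$ in moderately many points, each with moderately many partners, so it excludes moderately many points. Thus $x_\sigma$ can be taken from a grid in $\sigma$ of moderate height, specified before any choice is made.

Let $D$ be the intersection of $P$ with small closed cubes of moderate size centred at the points $x_\sigma$. By Lemma~\ref{lem:height}(iv) we can arrange that $F$ is injective on $(D\times I)\cup(P\times\set1)$. Put $P_1:=\cl{P\setminus D}$ and $Y:=F(P\times\set0)$.

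\emph{Step 1: the columns.} Apply Claim~\ref{cl:cylinder} with $P_0=D$, $Z=D\cap P_1$ and $X=P_1\cup F((Z\times I)\cup(D\times\set0))$. It gives
\[
P\searrow F(P_1\times I)\cup Y.
\]

\emph{Step 2: the rest of the track.} Let $Z_1$ be the part of $P_1$ in the $(k-1)$-skeleton of $K$. No point of $\Sigma$ lies over an open $k$-simplex. So Claim~\ref{cl:cylinder} gives
\[
F(P_1\times I)\cup Y\searrow F(Z_1\times I)\cup Y.
\]

\emph{Step 3: the walls.} Let $E$ be a wall over $\sigma$. Then $F(E)$ is a relatively open convex $k$-polytope with boundary in $P'$, and it misses the images of all other cells. Let $p_E\in F(E)$ be the image of the midpoint of $E\cap(\set{x_\sigma}\times I)$. It is at moderate distance from $\partial F(E)$ and from $F(Z_1\times I)$.

Inside a slightly shrunken copy of $F(E)$, push radially away from $p_E$ until $F(E)\cap F(Z_1\times I)$ is within $\mu$ of $\partial F(E)$. Damp this push to the identity over a small moderate distance in the orthogonal directions. The supports can be made pairwise disjoint, and disjoint from $P'$, $Y$ and the images of the other walls. Points move by at most $\eta/N$. Hence
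\[
F(Z_1\times I)\cup Y\searrow P'\cup Y.
\]

Now $\dim P'\leq k-1$ and $P'\subseteq\set{a-\eta\leq r\leq b+\eta}$. The inductive hypothesis, with $a-\eta,b+\eta,\eta$ in place of $a,b,\eps$, gives a moderate homeomorphism $H'$ taking $P'$ into $\set{r\leq a}$. Being inward, it takes $Y$ into $\set{r\leq a+2\eta}$. So it takes $B(P'\cup Y,\mu)$ into $\set{r\leq a+3\eta}$ for some moderate $\mu$. Since $P\searrow P'\cup Y$, the proposition follows.
\end{proof}

Replacing $a$ by $b$ in the definition of $\gamma$ gives the outward version of the proposition, in which $r\circ H\geq r-\eps$ and $H(P)\subseteq\set{r\geq b-\eps}$. We combine the two versions by Stallings' use of dual skeleta.

\begin{proof}[Proof of Theorem~\ref{thm:engulf} for $d\geq5$]
Fix $\eta$ much smaller than $\eps$ and take a standard lattice triangulation of $\R^d$ with moderate mesh at most $\eta/N$. Let $K$ be the complex generated by the simplices meeting $\set{a-3\eta\leq r\leq b+3\eta}$. Let $P$ be its $(d-3)$-skeleton, and let $P^*$ be the subcomplex of its barycentric subdivision spanned by the vertices outside $P$. Then $\dim P^*=2\leq d-3$.

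Apply Proposition~\ref{prop:pull} to $P$, and its outward version to $P^*$, with parameters $a-4\eta,b+4\eta,\eta$. We get moderate homeomorphisms $H_1,H_2$ and a moderate $\mu$ such that
\begin{align*}
U&:=H_1^{-1}(\set{r<a})\supseteq\set{r<a-\eta}\cup B(P,\mu),\\
V&:=H_2^{-1}(\set{r>b})\supseteq\set{r>b+\eta}\cup B(P^*,\mu).
\end{align*}
Define $\Theta$ on the barycentric subdivision of $\R^d$ by multiplying the barycentric coordinates at the vertices of $P^*$ by a large moderate number and renormalising. It is a moderate homeomorphism which preserves every simplex, fixes those not meeting $K$, and takes $K\setminus B(P,\mu)$ into $B(P^*,\mu)$. Each simplex outside $K$ lies in $U$ or in $V$. Hence $\Theta(\R^d\setminus U)\subseteq V$, and $H:=H_2\circ\Theta\circ H_1^{-1}$ has the required properties.
\end{proof}

\section{Engulfing in dimension three.}\label{s:three}

Here we find a ball of moderate geometry close to the image of a given cell, and push inside that ball. We quote two theorems.

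\begin{thm}[Meeks--Yau~\cite{MY}]\label{thm:MY}
Let $M$ be a compact Riemannian $3$-manifold with strictly convex boundary, and let $\Gamma\subseteq\partial M$ be a smooth Jordan curve which is null-homotopic in $M$. Among all discs in $M$ spanning $\Gamma$, singular ones included, there is one of least area which is smooth and properly embedded.
\end{thm}

Any boundary can be made strictly convex by a conformal factor between $1$ and $2$ which equals $1$ outside a thin collar.

\begin{thm}[Jakobsche~\cite{Jak}, special case]\label{thm:Jak}
For each $\eps>0$ there is $\delta>0$ with the following property. Let $f,g\colon S^3\to S^3$ be continuous. Suppose that there are a homotopy $g\circ f\simeq\id$ whose tracks have diameter less than $\delta$, and a homotopy $f\circ g\simeq\id$ whose tracks have $g$-images of diameter less than $\delta$. Then $g$ is within $\eps$ of a homeomorphism.
\end{thm}

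The homeomorphism may be taken to be a diffeomorphism~\cite{Mun}. We need no bound on its distortion, since we use it only where our metric is nearly degenerate.

Let $D_t\subseteq\R^2$ be the closed disc of radius $t$ about $0$. Put
\[
W:=D_2\times[-1,0],\qquad S_+:=D_1\times\set0,\qquad S_-:=\cl{\partial W\setminus S_+}.
\]
Fix $\eps\in(0,1/100)$. Let $\omega:=N^{-C_1}$, where $C_1$ is large in terms of $\eps$. Let $(f,g)$ be an $(N,\delta)$-pair in $\R^3$ with $f(0)=0$ and $N\delta\leq\omega^2/10$. After a slight perturbation, $g$ is smooth. Let $\mc S=\mc S_+\cup\mc S_-$ be an embedded sphere, divided into two discs. We call it \emph{$\eps$-fitted} if $g(\mc S_\pm)\subseteq B(S_\pm,\eps)$ and $g|_{\mc S}$ has non-zero degree about the centre of $W$.

\begin{lemma}\label{lem:area}
There is a smooth $\eps$-fitted sphere of moderate area.
\end{lemma}
\begin{proof}
Write $g=(\pi,g_3)$ with $\pi\in\R^2$, and $\varrho:=\norm\pi$.

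\emph{A least area disc.} The mappings $f,g$ and the straight line homotopies extend to $S^3$. So Theorem~\ref{thm:Jak} gives a smooth embedding $h_0\colon B(0,5)\to\R^3$ with $\norm{g\circ h_0-\id}_\infty\leq1/100$. Let $O:=\partial D_3\times\set0$, let $M:=\cl B(0,100N)\setminus h_0(B(O,1/4))$ and let $\Gamma:=h_0(\partial D_{11/4}\times\set0)$.

We multiply Euclidean lengths in $M$ by a smooth weight $\lambda$, the product of three factors. The first is a function of $|g_3|$. It equals $1$ for $|g_3|\leq\omega^2$, equals $1/\omega$ for $|g_3|\geq\omega$, and is within a factor $2$ of $|g_3|/\omega^2$ in between. The second is at most $1$, equals $1$ outside $g^{-1}(B(O,0.9))$, and is a very small constant on $g^{-1}(B(O,0.7))$. The third makes $\partial M$ convex. Until the last paragraph of the proof, areas are taken in this metric.

The disc $f(D_{5/2}\times\set0)$ has area at most $CN^2$. Its boundary is homotopic to $\Gamma$ in $M\cap g^{-1}(B(O,0.7))$, through $f\circ g\circ h_0$ and $h_0$. We take the small constant so that this homotopy has area at most $1$. Theorem~\ref{thm:MY} gives an embedded least area disc $\Delta$ spanning $\Gamma$, with $\area(\Delta)\leq CN^2$. For a Jordan curve $\gamma\subseteq\Delta$, let $\Delta_\gamma$ be the subdisc it bounds. It has least area among the discs spanning $\gamma$.

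We recall the lower density bound. Let $y\in\Delta$, and suppose that $B(y,s)$ misses the removed solid torus and that $\lambda$ varies by a bounded factor on $B(y,s)\cap M$. Then
\begin{equation}\label{eq:density}
\text{the component of $y$ in $\Delta\cap B(y,s)$ has area at least }c\lambda(y)^2s^2.
\end{equation}
Indeed, coning off its outer boundary curve shows that its Euclidean area $A(s)$ satisfies $A\leq C(A')^2$. Applying \eqref{eq:density} where $\lambda\geq1/\omega$ gives
\begin{equation}\label{eq:thin}
|g_3|\leq CN^2\omega\qquad\text{on }\Delta\cap\set{\varrho\leq2}.
\end{equation}

\emph{Level curves.} A \emph{level curve} is a component $\gamma$ of $\Delta\cap\set{\varrho=t}$ for a regular value $t\in[1/2,3/2]$. It is \emph{essential} if $\pi(\gamma)$ has non-zero winding number about $0$. In that case $\gamma$ has Euclidean length at least $1/N$. Also $\pi(\Delta_\gamma)\supseteq D_{1/2}$, so $\area(\Delta_\gamma)\geq c/N^2$.

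Move each $y\in\gamma$ along a segment to $f(g(y))$, and then along the path $f(\pi(y),s\,g_3(y))$ as $s$ decreases from $1$ to $0$. By \eqref{eq:thin} these tracks have length at most $CN^3\omega$, and $\lambda\leq C\lambda(y)$ along them. If $\gamma$ is inessential, the resulting curve contracts within $f(\partial D_t\times\set0)$ and so bounds a disc of zero area. Writing $d\ell$ for Euclidean length, we get
\begin{equation}\label{eq:iso}
\area(\Delta_\gamma)\leq CN^5\omega\int_\gamma\lambda^2\,d\ell\qquad\text{for inessential }\gamma.
\end{equation}
For Borel sets $E\subseteq\Delta$, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_{1/2}^{3/2}\int_{E\cap\set{\varrho=t}}\lambda^2\,d\ell\,dt\leq N\area(E).
\end{equation}
Call a regular value $t\in[3/4,5/4]$ \emph{good} if the inner integral for $E=\Delta$ is at most $\omega^{-1/2}$. The other values in this interval have measure at most $CN^3\omega^{1/2}$.

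\begin{claim}\label{cl:feeler}
If $\gamma$ is an inessential curve on a good level $t$, then $|\varrho-t|<\omega^{1/4}$ on $\Delta_\gamma$.
\end{claim}
\begin{proof}
By \eqref{eq:iso}, $\area(\Delta_\gamma)\leq CN^5\omega^{1/2}$, so every level curve in $\Delta_\gamma$ is inessential. Put $w:=\omega^{1/4}/20$ and suppose that $\varrho(y)=t+20w$ for some $y\in\Delta_\gamma$; the case $t-20w$ is symmetric. On each regular level in $(t,t+w)$, some curve in $\Delta_\gamma$ encloses $y$. By \eqref{eq:coarea} and \eqref{eq:iso}, one of these bounds a disc of area at most
\[
CN^6\omega w^{-1}\area(\Delta_\gamma)\leq\omega^{1/2}\area(\Delta_\gamma).
\]
After ten such steps we have a disc containing $y$, of area at most $\omega^5$, whose boundary lies below the level $t+10w$. This contradicts \eqref{eq:density} with $s=\omega^2/N$.
\end{proof}

\emph{Two nested curves.} Choose at least $\omega^{-1/8}$ good levels $t_1<t_2<\dots$ in $[1,1+\eps/4]$, with gaps of at least $2\omega^{1/4}$. Winding numbers are additive, so each level contains an essential curve, and each essential curve encloses one on every lower level. Let $a_i$ be the least value of $\area(\Delta_\gamma)$ over the essential curves on the level $t_i$. Then $a_{i+1}-a_i\leq CN^2\omega^{1/8}$ for some $i$. Let $\gamma$ attain $a_{i+1}$, and let $\gamma'$ be an innermost essential curve of the level $t_i$ in $\Delta_\gamma$.

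Remove from the interior of $\Delta_{\gamma'}$ the discs bounded by inessential curves of the level $t_i$. What is left is connected and avoids that level. It contains a zero of $\pi$, since $\Delta_{\gamma'}$ does and the removed discs do not, by Claim~\ref{cl:feeler}. So $\varrho<t_i$ on it. The same applies to $\gamma$, which is innermost by minimality. Thus
\begin{equation}\label{eq:caps}
\varrho\leq t_i+\omega^{1/4}\text{ on }\Delta_{\gamma'},\qquad\varrho\leq t_{i+1}+\omega^{1/4}\text{ on }\Delta_\gamma.
\end{equation}
The annulus $\mc A:=\Delta_\gamma\setminus\Delta_{\gamma'}$ has area at most $CN^2\omega^{1/8}$. By \eqref{eq:coarea}, some good level in $[1-\eps/2,1-\eps/4]$ has no essential curve in $\mc A$. Claim~\ref{cl:feeler} then shows that $\varrho\geq1-3\eps/4$ on $\mc A$. Together with \eqref{eq:thin} and \eqref{eq:caps}, this gives $g(\Delta_{\gamma'})\subseteq B(S_+,\eps)$ and $g(\cl{\mc A})\subseteq B(S_-,\eps)$. Both surfaces have Euclidean area at most $CN^2$.

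\emph{Closing the sphere.} Attach to $\mc A$ along $\gamma$ the homotopy described before \eqref{eq:iso}. Then attach the $f$-image of a contraction of $\pi(\gamma)$ in the closure of $\partial W\setminus(D_{t_{i+1}}\times\set0)$. As $\gamma$ has length at most $\omega^{-1/2}$, we get a singular disc of moderate Euclidean area in $g^{-1}(B(S_-,\eps))$. By \eqref{eq:thin} and \eqref{eq:caps}, the attached part misses $\Delta_{\gamma'}$. Let $M'$ be a smooth compact neighbourhood of this singular disc in $g^{-1}(B(S_-,\eps))$, less a thin regular neighbourhood of $\Delta_{\gamma'}$. The annulus crosses $\partial M'$ in a Jordan curve parallel to $\gamma'$. By Theorem~\ref{thm:MY}, this curve bounds an embedded disc $\mc S_-\subseteq M'$ of moderate area. Let $\mc S_+$ be the subdisc of $\Delta$ with the same boundary, and smooth the corner. The degree, computed at the centre of $S_+$, is up to sign the winding number of $\pi(\gamma')$, which is non-zero.
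\end{proof}

\begin{lemma}\label{lem:ball}
There is a locally moderate embedding $\beta\colon B(0,2)\to\R^3$ such that the images of the two closed hemispheres of $\partial B(0,1)$ form a $4\eps$-fitted sphere.
\end{lemma}
\begin{proof}
Let $\mc S$ be given by Lemma~\ref{lem:area}. We begin with a form of Kneser's normalisation. Take a cubical grid of moderate mesh, much smaller than $\eps/N$. By averaging over small translations, we may assume that $\mc S$ is transverse to the grid and meets its edges in moderately many points.

Let $G$ be a component of the intersection of $\mc S$ with the $2$-skeleton. A thin neighbourhood of $G$ in $\mc S$ is a planar surface, and each of its boundary curves lies in one cube. Capping these curves off within their cubes gives a sphere $\mc S_G$. The cycles $\mc S$ and $\sum_G\mc S_G$ differ by cycles contained in single cubes. So $g$ has non-zero degree on some $\mc S_G$, which we fix.

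We can realise $\mc S_G$ as an embedded polyhedron of moderate height. Space the vertices of $G$ evenly along each grid edge. In each face, run the ends of the arcs radially inwards to points in strictly convex position, and join them by chords. In a cube $Q$, each curve bounds a disc in $\partial Q$ missing a chosen corner, and these discs are nested or disjoint. Push them radially into $Q$, the larger discs deeper, and use them as the caps.

By Lemma~\ref{lem:height}(ii), make $\mc S_G$ a full subcomplex of a fine triangulation of moderate height. Let $\ell$ be the simplicial function equal to $0$ at its vertices and $1$ at all others. Let $\mc S'$ be a component of $\set{\ell=1/2}$. It is a sphere of moderate height, isotopic to $\mc S_G$ by a small isotopy. The join segments between $\set{\ell=0}$ and $\set{\ell=1}$ give it a two-sided collar $\set{1/4<\ell<3/4}$, which is moderate in each simplex.

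In $\mc S$, two points outside $g^{-1}(B(S_\mp,\eps))$ are joined by a path in $g^{-1}(B(S_\pm,\eps))$. A path leaving the neighbourhood of $G$ must return across the same boundary curve, so it can be short-cut within one cube. Hence $\mc S'$ has the same property with $2\eps$. Triangulate $\mc S'$ finely, and let $A_\pm$ be the union of the triangles on which $\dist(g,S_\mp)\geq3\eps$. These two sets are disjoint, and each lies in a single component of the complement of the other.

Fill in a regular neighbourhood of $A_+$ to get disjoint discs missing $A_-$. Join these by a forest missing $A_-$, and take a regular neighbourhood again. After a bounded number of barycentric subdivisions, this divides $\mc S'$ into two triangulated discs $\mc S'_\pm$ missing $A_\mp$. With this division $\mc S'$ is $4\eps$-fitted.

By~\cite{FPP}, a plane graph with $n$ vertices has an equivalent straight line drawing with integer coordinates of size $O(n)$. So each of the two discs is the image of a plane polygon under a moderate PL mapping. By~\cite{Kov}, an $L$-bilipschitz mapping of the unit circle into the plane has an $O(L)$-bilipschitz extension to the disc. We can thus parametrise $\mc S'_\pm$ moderately by the two hemispheres, with the same values on the equator. With the collar, this gives a locally moderate embedding of a shell. Apply Lemma~\ref{lem:schoenflies}.
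\end{proof}

\begin{prop}\label{prop:cell}
Let $(W',S'_+,S'_-)$ be the image of $(W,S_+,S_-)$ under a fixed bilipschitz homeomorphism of $\R^3$, and fix $\eta>0$. There is $C$ such that every $(N,N^{-C})$-pair admits a moderate homeomorphism $H$, supported in $g^{-1}(B(W',\eta))$, with the following property. If $\dist(g(y),S'_-)\geq\eta$, then either $g(H(y))\in B(S'_+,\eta)$, or $H(y)=y$ and $g(y)\notin W'$.
\end{prop}
\begin{proof}
After a change of coordinates in the source, the triple is $(W,S_+,S_-)$. Apply Lemma~\ref{lem:ball} with $\eps$ much smaller than $\eta$, and put $\mc B:=\beta(\cl B(0,1))$. By the degree condition, $\mc B$ contains a $g$-preimage of the centre of $W$.

Each $y$ is joined to $f(g(y))$ by a segment on which $g$ varies by at most $N\delta$. Using also $f$-images of segments and rays, we see the following for $y$ with $\dist(g(y),\partial W)\geq5\eps$. If $g(y)\in W$, then $y$ is joined to that preimage by a path missing $\partial\mc B$. Otherwise it is so joined to infinity. Hence such a point $y$ lies in $\mc B$ exactly when $g(y)\in W$.

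Identify the unit ball with a double cone, the hemispheres with its two halves, and move points parallel to the axis. For any moderate $\mu$ this gives a moderate homeomorphism of the ball which fixes the boundary and takes all points at distance at least $\mu$ from the lower hemisphere to within $\mu$ of the upper one. Conjugate it by $\beta$, with $\mu$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:engulf} for $d=3$]
Cover $S^2$ by open round discs $O_1,\dots,O_n$ of small fixed radius. Divide them into an absolutely bounded number of families, each consisting of discs with disjoint closures, and number them family by family. Let $(\phi_j)$ be a subordinate smooth partition of unity. For a fixed $\tau$ much smaller than $\eps/n$, put
\[
\psi_j:=a+(b-a+\eps/2)\sum_{i\leq j}\phi_i-2j\tau,\qquad Y_j:=\set{x\neq0\colon\norm x\geq\psi_j(x/\norm x)}.
\]
Let $W_j$ be the lens over $\cl{O_j}$ between the radial graphs of $\psi_{j-1}-\tau$ and $\psi_j+\tau+\tau\dist(\cdot,\partial O_j)$. With its upper and lower faces it is a triple as in Proposition~\ref{prop:cell}. The lower face misses $Y_{j-1}$, the upper face lies in the interior of $Y_j$, and $Y_{j-1}\setminus W_j\subseteq Y_j$.

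For a small fixed $\eta$, the proposition therefore gives a moderate $H_j$ taking $g^{-1}(Y_{j-1})$ into $g^{-1}(Y_j)$. Put $H:=H_n\circ\dots\circ H_1$. It is moderate because $n$ is fixed, and (ii) holds because $\psi_0=a$ and $\psi_n>b$. Each point is moved at most once by each family, which gives (i).
\end{proof}

\section{Construction of the models.}\label{s:models}

Throughout this section $d\geq3$, $d\neq4$ and $0<\eps<1/10$. The first lemma is a standard form of quantitative differentiation; compare~\cite{Dor}.

\begin{lemma}\label{lem:seed}
There is $C$ with the following property. Let $(f,g)$ be an $(L,1)$-pair with $L\geq2$, let $x_0\in\R^d$ and let $\rho_0\geq2/\eps$. Then there is an $(\eps,2L)$-model on some ball of radius at least $\rho_0$ contained in $B(x_0,\exp(L^C)\rho_0)$.
\end{lemma}
\begin{proof}
Let $m$ be an integer comparable to a large multiple of $L^2/\eps$, and let $n:=m^{d+2}$. Subdivide the cube of side $2m^n\rho_0$ centred at $x_0$ repeatedly into $m^d$ equal cubes. The averages of $Df$ over the cubes of successive generations form a martingale bounded by $\sqrt d\,L$ in the Hilbert--Schmidt norm. Its increments are orthogonal. So on some cube $Q$ of generation less than $n$, the next increment has mean square at most $dL^2/n$.

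Let $A$ be the average of $Df$ over $Q$, and let $2\rho$ be the side of $Q$. The average over each child of $Q$ differs from $A$ by at most $\sqrt d\,L/m$. Summing along rows of children, we find that $f$ is within $C_dL\rho/m$ on $Q$ of an affine mapping $h$ with derivative $A$. Hence $\norm{g\circ h-\id}_\infty\leq1+C_dL^2\rho/m\leq\eps\rho$ on $Q$. Clearly $\norm{Av}\leq L\norm v$, and testing on antipodal points of the inscribed ball gives $\norm{Av}\geq\norm v/(2L)$.
\end{proof}

Next we approximate a conjugated dilation by stacking engulfings, as Connell does in~\cite{Con}.

\begin{lemma}\label{lem:dilate}
There is $C$ such that the following holds for every $(N,N^{-C})$-pair. If one of the balls $B_1:=\cl B(3e_1,1)$ and $B_2:=10B_1$ carries an $(\eps,M)$-model, then the other carries a $(2\eps,N^CM)$-model.
\end{lemma}
\begin{proof}
Let $1=a_0<\dots<a_n=5$ be equally spaced, with gap $\eta\leq\eps/200$. Let $H_j$ be given by Theorem~\ref{thm:engulf} for $a=a_j$, $b=10a_j$ and tolerance $\eta/(n+1)$. Put $H:=H_0\circ\dots\circ H_n$.

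The mappings $H_i$ with $i>j$ fix $\set{r<a_j}$ pointwise. Those with $i<j$ preserve $\set{r\leq10a_j}$, and those with $i\leq j$ preserve $\set{r\leq10a_j+\eta}$. Therefore
\[
\set{r\leq10a_j}\subseteq H(\set{r<a_j})\subseteq\set{r\leq10a_j+\eta}.
\]
Also $H$ changes $\theta$ by at most $\eta$. It follows that $\norm{g\circ H-10g}\leq\eps$ on $\set{1\leq r<5}$, and that the image of this set contains $\set{11\leq r\leq50}$. If $h$ is a model on $B_1$, use $x\mapsto H(h(x/10))$. If it is a model on $B_2$, use $x\mapsto H^{-1}(h(10x))$.
\end{proof}

Iterating this lemma across many scales would multiply the constants. Instead we compress all the scales into one.

\begin{lemma}\label{lem:transport}
There is $C$ such that the following holds for every $(L,1)$-pair. Let $T\geq L\geq2$, $\rho\geq T^C$, $10\leq\rho'/\rho\leq e^T$ and $z\in\R^d$. If one of the balls $z+\rho B_1$ and $z+\rho'B_1$ carries an $(\eps,M)$-model, then the other carries a $(2\eps,T^CM)$-model.
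\end{lemma}
\begin{proof}
Translate so that $z=0=f(0)$. Let $\kappa(x):=s(x)x$, where
\[
s(x):=\begin{cases}
1/\rho&\text{if }\norm x\leq5\rho,\\
(\norm x/5\rho)^{\alpha-1}/\rho&\text{if }5\rho\leq\norm x\leq\rho',\\
10/\rho'&\text{if }\norm x\geq\rho',
\end{cases}
\qquad\alpha:=\frac{\log2}{\log(\rho'/5\rho)}\in\Bigl[\frac1{2T},1\Bigr].
\]
Then $\kappa$ is a homeomorphism taking the two balls to $B_1$ and $B_2$, and it is linear on the double of each. The singular values of $D\kappa(x)$ lie between $\alpha s(x)$ and $s(x)$.

Each of $f$ and $g$ changes $\max\set{\norm x,\rho}$ by a factor of at most $2L$, so it changes $s$ by at most that factor. By the chain rule, $\kappa f\kappa^{-1}$ and $\kappa g\kappa^{-1}$ are $4TL^2$-Lipschitz. As $\lip(\kappa)\leq1/\rho$, they form a $(4TL^2,1/\rho)$-pair. For large $C$, Lemma~\ref{lem:dilate} applies to this pair.

Conjugation by $\kappa$ takes models on the two given balls to models for the new pair on $B_1$ and $B_2$, and back, without changing the tolerance. The image of a model on $\rho B_1$ lies in $\set{\rho/(2L)\leq\norm y\leq6L\rho}$, where $\rho\kappa$ is bilipschitz with constant polynomial in $T$. The same holds for $\rho'$. So conjugation changes bilipschitz constants by a factor polynomial in $T$.
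\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
Write the given ball as $z_0+\rho_0B_1$. Lemma~\ref{lem:seed} provides an $(\eps,2L)$-model on a ball $z_1+\rho_1B_1$ with $\rho_1\geq\rho_0$. Put
\[
\rho':=10\rho_1+\norm{z_1-z_0}/\eps.
\]
Then $\rho'\leq e^T\rho_0$, where $T$ is a fixed power of $L$ which does not depend on $\rho_0$. So Lemma~\ref{lem:transport} is available once $\rho_0$ exceeds a larger fixed power of $L$.

It gives a model on $z_1+\rho'B_1$ with tolerance $2\eps$. Precomposing with the translation by $z_1-z_0$ gives one on $z_0+\rho'B_1$ with tolerance $3\eps$. A second application of Lemma~\ref{lem:transport} gives a $(6\eps,L^C)$-model on $z_0+\rho_0B_1$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Gluing of the models.}\label{s:glue}

The following is a form of Sullivan's Lipschitz version~\cite{Sul,TV} of the Edwards--Kirby theorem~\cite{EK}, and the construction is his. Two features matter to us: $\delta$ does not depend on $N$, and the resulting constant is polynomial. We use the theorem of Deligne and Sullivan~\cite{Sul} that for each $m\geq2$ there is a closed hyperbolic $m$-manifold $Q$ such that $Q$ minus a point immerses smoothly in $\R^m$. For $m=1$ we take $Q$ to be a circle.

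\begin{lemma}\label{lem:sullivan}
Let $K\subseteq U\subseteq\R^d$, with $K$ compact and $U$ open, and let $\eps>0$. There are $\delta>0$ and $C$ with the following property. For every $N\geq2$ and every locally $N$-bilipschitz embedding $h\colon U\to\R^d$ with $\norm{h-\id}_\infty\leq\delta$, there is an $N^C$-bilipschitz homeomorphism $h'$ of $\R^d$ with $h'=h$ on $K$ and $\norm{h'-\id}_\infty\leq\eps$.
\end{lemma}
\begin{proof}
Call an embedding constructed from $h$ \emph{small} if it is locally moderate and tends uniformly to the identity as $\delta\to0$, independently of $N$. All sets and auxiliary mappings below are fixed.

First consider a handle. Let $k+m=d$, and let $\sigma\subseteq\R^k$ be a $k$-simplex with $0$ in its interior. Let $h$ be a small embedding of $\R^k\times B^m$ which is the identity outside $t\sigma\times B^m$, where $t<1$. We construct a small homeomorphism $h'$, supported in $\sigma\times\cl{B^m}$, which equals $h$ on a fixed neighbourhood of $\sigma\times\set0$. For $m=0$ take $h'=h$.

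For $m\geq1$, regard $B^m$ as the Poincar\'e ball and let $\varpi\colon B^m\to Q$ be the universal covering. Choose $q\neq\varpi(0)$ and an immersion $\iota\colon Q\setminus\set q\to\frac12B^m$ with $\iota\circ\varpi=\id$ near $0$. Let $D$ be a small disc about $q$. Using local inverses of $\id\times\iota$, lift $h$ to a small embedding of $\R^k\times(Q\setminus D)$ into $\R^k\times Q$. Extend it by the identity to the complement of the cell $t\sigma\times D$. By Lemma~\ref{lem:schoenflies}, applied in a chart around this cell, it can be modified near the cell to a small homeomorphism of $\R^k\times Q$ supported in $\sigma\times Q$. Lift this to a homeomorphism $\tilde h$ of $\R^k\times B^m$ which is small for the product of the Euclidean and hyperbolic metrics. Then $\tilde h=h$ near $\sigma\times\set0$.

Put $\phi(y):=\min\set{1,2-2\norm y}$ and $J(x,y):=(\phi(y)x,y)$ on $\sigma\times B^m$. As a mapping from the product metric to the Euclidean one, $J$ multiplies lengths by $\phi(y)$, up to a bounded factor. Since $\tilde h$ has bounded displacement, it changes $\phi$ by a bounded factor. Hence $h':=J\tilde hJ^{-1}$ is small in the Euclidean metric. Its displacement tends to $0$ as $\norm y\to1$, so it extends by the identity.

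In general, cover $K$ by a finite simplicial complex in $U$ and take its simplices in order of increasing dimension. Suppose that $h$ is the identity on a fixed neighbourhood of the earlier ones. A slightly shrunken copy $\sigma$ of the next simplex, thickened a little in the normal directions, is a handle as above and misses the earlier simplices. Replace $h$ by $(h')^{-1}\circ h$, which is the identity near this simplex too. After a fixed number of steps $h$ has become the identity near $K$. The composition of the mappings $h'$ is the required homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Rescale so that $\rho=10\sqrt d$, and put $\eta_0:=\eps_0\rho$. Then $(f,g)$ is an $(L,\eta_0/L)$-pair. For $v\in\Z^d$ let $h_v$ be the model on $\cl B(v,\rho)$. We first check that
\begin{equation}\label{eq:onto}
g^{-1}(B(v,\rho/2))\subseteq h_v(B(v,\rho)).
\end{equation}
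Let $y$ belong to the left-hand side. On $\partial B(v,\rho)$, the homotopies $h_v\simeq f\circ g\circ h_v\simeq f$ have $g$-images within $O(\eta_0)$ of that sphere, so they miss $y$. Moreover, $f$ is a proper homotopy equivalence and $f^{-1}(y)\subseteq B(v,\rho)$. So $h_v$ has degree $\pm1$ at $y$, which proves \eqref{eq:onto}.

Colour $\Z^d$ with the colours $1,\dots,2^d$ according to the parities of the coordinates. Let $Q_v(t):=v+(-t,1+t)^d$, and let $U_j(t)$ be the union of the cubes $Q_v(t)$ of colour at most $j$. We construct locally $M^C$-bilipschitz embeddings $G_j$ of $U_j(4^{-j})$ with $\norm{g\circ G_j-\id}_\infty\leq\eta_j$. Here $\eta_0\leq\eta_1\leq\dots$, and $\eta_j\to0$ as $\eps_0\to0$, independently of $L$ and $M$. We start with the empty mapping $G_0$.

Given $G_j$, put $t:=4^{-j-1}$ and let $v$ have colour $j+1$. By \eqref{eq:onto}, $h_v^{-1}\circ G_j$ is defined on $U_j(4t)\cap Q_v(1)$. It is within $\eta_0+\eta_j$ of the identity, because both errors are measured through $g$. Lemma~\ref{lem:sullivan} gives an $M^C$-bilipschitz homeomorphism $k_v$ close to the identity which agrees with it on $U_j(t)\cap Q_v(1/2)$. The constants do not depend on $v$, by periodicity. Define
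\[
G_{j+1}:=G_j\ \text{ on }U_j(t),\qquad G_{j+1}:=h_v\circ k_v\ \text{ on }Q_v(t).
\]
If $G_{j+1}(x)=G_{j+1}(x')$, then $\norm{x-x'}\leq2\eta_{j+1}$. So either both points lie in $U_j(t)$, or both lie in one cube $Q_v(1/2)$ of colour $j+1$, where $G_{j+1}$ agrees with $h_v\circ k_v$. In either case $x=x'$. This completes the induction.

The mapping $G:=G_{2^d}$ is a locally $M^C$-bilipschitz embedding of $\R^d$. It is proper, because $g\circ G$ is close to the identity. Hence it is an $M^C$-bilipschitz homeomorphism of $\R^d$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Adi} F.~Adiceam. Open problems and conjectures related to the theory of mathematical quasicrystals. \emph{Arnold Math. J.} 2 (2016), 579--592.
\bibitem{ATV} P.~Alestalo, D.~A.~Trotsenko and J.~V\"ais\"al\"a. Linear bilipschitz extension property. \emph{Siberian Math. J.} 44 (2003), 959--968.
\bibitem{Bin} R.~H.~Bing. Radial engulfing. In \emph{Conference on the Topology of Manifolds}, Prindle, Weber \& Schmidt, 1968, 1--18.
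\bibitem{CF} T.~A.~Chapman and S.~Ferry. Approximating homotopy equivalences by homeomorphisms. \emph{Amer. J. Math.} 101 (1979), 583--607.
\bibitem{Con} E.~H.~Connell. Approximating stable homeomorphisms by piecewise linear ones. \emph{Ann. of Math.} 78 (1963), 326--338.
\bibitem{DP} S.~Daneri and A.~Pratelli. A planar bi-Lipschitz extension theorem. \emph{Adv. Calc. Var.} 8 (2015), 221--266.
\bibitem{DS} S.~K.~Donaldson and D.~P.~Sullivan. Quasiconformal 4-manifolds. \emph{Acta Math.} 163 (1989), 181--252.
\bibitem{Dor} J.~R.~Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.
\bibitem{DK1} M.~Dymond and V.~Kalu\v{z}a. Planar bilipschitz extension from separated nets. \emph{J. London Math. Soc.} (2026); arXiv:2410.22294.
\bibitem{DK2} M.~Dymond and V.~Kalu\v{z}a. Extending bilipschitz mappings between separated nets. arXiv:2507.22007.
\bibitem{EK} R.~D.~Edwards and R.~C.~Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math.} 93 (1971), 63--88.
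\bibitem{FPP} H.~de~Fraysseix, J.~Pach and R.~Pollack. How to draw a planar graph on a grid. \emph{Combinatorica} 10 (1990), 41--51.
\bibitem{Geh} F.~W.~Gehring. Extension theorems for quasiconformal mappings in $n$-space. \emph{J. Analyse Math.} 19 (1967), 149--169.
\bibitem{HST} J.~Hass, J.~Snoeyink and W.~P.~Thurston. The size of spanning disks for polygonal curves. \emph{Discrete Comput. Geom.} 29 (2003), 1--17.
\bibitem{Jak} W.~Jakobsche. Approximating homotopy equivalences of 3-manifolds by homeomorphisms. \emph{Fund. Math.} 130 (1988), 157--168.
\bibitem{Kov} L.~V.~Kovalev. Optimal extension of Lipschitz embeddings in the plane. \emph{Bull. London Math. Soc.} 51 (2019), 622--632.
\bibitem{MY} W.~H.~Meeks~III and S.-T.~Yau. The existence of embedded minimal surfaces and the problem of uniqueness. \emph{Math. Z.} 179 (1982), 151--168.
\bibitem{Mun} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.} 72 (1960), 521--554.
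\bibitem{Nab} A.~Nabutovsky. Non-recursive functions, knots ``with thick ropes'', and self-clenching ``thick'' hyperspheres. \emph{Comm. Pure Appl. Math.} 48 (1995), 381--428.
\bibitem{Sta} J.~Stallings. The piecewise-linear structure of Euclidean space. \emph{Proc. Cambridge Philos. Soc.} 58 (1962), 481--488.
\bibitem{Sul} D.~Sullivan. Hyperbolic geometry and homeomorphisms. In \emph{Geometric Topology}, Academic Press, 1979, 543--555.
\bibitem{Tuk} P.~Tukia. The planar Sch\"onflies theorem for Lipschitz maps. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 5 (1980), 49--72.
\bibitem{TV} P.~Tukia and J.~V\"ais\"al\"a. Lipschitz and quasiconformal approximation and extension. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981), 303--342.
\bibitem{Zee} E.~C.~Zeeman. \emph{Seminar on Combinatorial Topology}. IH\'ES, 1963.
\end{thebibliography}
\end{document}
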